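# A short proof of the conformal bootstrap for boundary Liouville theory, for all γ ∈ (0,2)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guillarmou, Rhodes and Wu proved the bootstrap formula for Liouville theory on bordered surfaces, assuming $\gamma<\sqrt2$ when the bulk cosmological constant is positive. We give a short derivation from Segal's axioms that treats circles and arcs together. It needs no meromorphic continuation of a resolvent and no differentiability theory for amplitudes. It also never uses the form domain of the Hamiltonian, so it covers every $\gamma\in(0,2)$.

## 1. Introduction

**Known results.** On closed surfaces the bootstrap formula is due to Guillarmou, Kupiainen, Rhodes and Vargas [GKRV1, GKRV2]. Wu [Wu] treated the annulus cut along a circle. For general bordered surfaces, Guillarmou, Rhodes and Wu proved Segal's axioms in [GRW1] and the bootstrap formula in [GRW2, Theorems 1.1 and 10.4], for $\gamma<\sqrt2$ or $\mu=0$. To my knowledge this is the only previous proof. The restriction arises because for $\gamma\ge\sqrt2$ no tractable core is known for the form of the boundary Hamiltonian [GRW1, §1].

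**What is new.** We prove the theorem of [GRW2] by a shorter argument and remove the restriction on $\gamma$. We use no statement of [GRW2], and neither the bulk spectral theorem nor the bulk Ward identities.

| Step | In [GRW2] | Here |
|---|---|---|
| Spectrum | Parametrices and analytic Fredholm theory on an infinitely ramified surface (Appendix B, building on [GKRV1, §6]) | A positive commutator and Pearson's theorem (§5) |
| Virasoro structure | Generators as forms, differentiability of annulus amplitudes, corner anomalies, continuation of all descendants (§7, Appendix B) | An isometry of a finite-dimensional space is onto (§6) |
| Ward identities and doubling | Variation formulas and a case-by-case comparison of recursions (§9) | One explicit sewing identity (§7) |

The main point is that we construct only the primary states. Their matrix elements under annuli are the same as in the free theory. This embeds half of the free theory isometrically into the Liouville theory, and counting multiplicities shows that the embedding is onto.

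**Credit.** The plan of cutting, expanding and applying Ward identities is that of [GKRV2, GRW2]. Computing norms by doubling and removing collars are devices from those papers and [BGKR]. Formula (3.4) is a version of the annulus operator of [BGKRV]. In [GKRV1], the commutator with $\partial_c$ excludes eigenvalues and a resolvent formula defines the primary states. The wave-operator picture goes back to Teschner [T], and the doubling of blocks to Cardy [C].

## 2. Setting and statement

### 2.1 Amplitudes

Put $Q=\frac\gamma2+\frac2\gamma$, $c_L=1+6Q^2$ and $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$. Circles and interior points have *type* $\varepsilon=2$. Arcs ending on the boundary and boundary points have type $\varepsilon=1$. In type 1, "disc" and "annulus" mean upper halves, and all maps are real.

A marked point of weight $\alpha$ carries $V_\alpha=e^{\varepsilon\alpha\phi/2}$. The *potential* is the Gaussian multiplicative chaos
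$$M(\phi)=\mu\int e^{\gamma\phi}\,d\mathrm v+\int\mu^{\rm b}e^{\gamma\phi/2}\,d\ell,$$
where $\mu\ge0$, and $\mu^{\rm b}\ge0$ is constant between marked points.

Boundary data are series $\varphi=c+\sum_{n\ge1}(\varphi_nz^n+\bar\varphi_n\bar z^n)$ on the unit circle $\mathbb T$, also read as harmonic functions on the disc $\mathbb D$. Under $\mathbb P$ the $\varphi_n$ are independent centred Gaussians with $\mathbb E|\varphi_n|^2=1/(2n)$. They are complex in type 2 and real in type 1. Set
$$\mathcal F=L^2(\mathbb P),\qquad \mathcal H=L^2(\mathbb R,dc)\otimes\mathcal F,\qquad \mathcal H_{\pm\delta}=e^{\mp\delta|c|}\mathcal H,\qquad e_\alpha=e^{\varepsilon(\alpha-Q)c/2}.$$
The *level* $N$ of a Wick monomial counts $\varphi_n$ and $\bar\varphi_n$ with weight $n$. The Wick monomials span $\mathcal F^{\rm fin}$.

A *piece* $\Sigma$ is a compact Riemannian surface with corners as in [GRW1]. Its boundary consists of a Neumann part and of *holes*, which are analytically parametrised Dirichlet circles or arcs. Metrics are admissible: they are smooth on the Neumann double $\Sigma^\#$ and equal $|dz|^2/|z|^2$ near the holes. If there is no Neumann boundary, $\Sigma^\#=\Sigma\sqcup\bar\Sigma$.

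For a functional $F\ge0$ the free amplitude is
$$\mathcal A^0_\Sigma[F](\varphi)=(\det\Delta)^{-1/2}e^{-\frac12(\varphi,(\mathbf D_\Sigma-\mathbf D)\varphi)}\,\mathbb E\Big[F(\phi)\prod_jV_{\alpha_j}(x_j)\,e^{-\frac Q{4\pi}\int\mathrm{Scal}\cdot\phi\,d\mathrm v}\Big].$$
Here $\phi$ is the mixed Dirichlet–Neumann free field $X$ plus the harmonic extension of $\varphi$. The operators $\mathbf D_\Sigma$ and $\mathbf D$ are the Dirichlet-to-Neumann maps of $\Sigma$ and of the disc. If there are no holes, $\phi=c+X$ and the prefactor becomes $\frac1{2\pi}(\mathrm{vol}/\det'\Delta)^{1/2}\int dc$.

The Liouville amplitude is $\mathcal A_\Sigma=\mathcal A^0_\Sigma[e^{-M}]$. Without holes, the correlation function is $\langle\prod V_{\alpha_j}\rangle_\Sigma=2\pi\mathcal A_\Sigma$. These definitions are invariant under all isometries, including those that reverse orientation.

The *cap* is the disc with a fixed rotation-invariant admissible metric equal to $|dz|^2$ near $0$. With a point of weight $\alpha$ at its centre, a direct Gaussian computation gives $\mathcal A^0[1]=\mathsf z_\varepsilon e_\alpha$, with $\mathsf z_\varepsilon>0$ independent of $\alpha$. For real $\alpha<Q$ we write its Liouville amplitude as $\mathsf z_\varepsilon\Psi_\alpha$. Capping all holes of $\Sigma$ gives $\hat\Sigma$.

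### 2.2 Results used

The following hold for all $\gamma\in(0,2)$.

**(G) Gluing** [GRW1, Prop. 6.1; GKRV2, Prop. 5.1]. If $\Sigma$ is obtained by gluing $\Sigma_1$ to $\Sigma_2$ along some holes, then for measurable $F_1,F_2\ge0$,
$$\mathcal A^0_\Sigma[F_1\otimes F_2]=\int\mathcal A^0_{\Sigma_1}[F_1]\,\mathcal A^0_{\Sigma_2}[F_2]\prod_{\rm seams}\kappa_\varepsilon\,dc\,d\mathbb P,\qquad \kappa_1=(2\pi)^{-3/4},\quad\kappa_2=(\sqrt2\pi)^{-1}.$$
The references include a factor $e^{-M}$, which can be absorbed into $F_i$. In the free theory the weights are unrestricted, since a regularised vertex operator is itself a functional.

**(W) Weyl covariance** [GRW1, Prop. 5.9; GKRV2, §4; Wu]. Let $S(g,e^\omega g)=\frac1{96\pi}\int(|d\omega|^2+2\,\mathrm{Scal}\cdot\omega)\,d\mathrm v_g$. Replacing $g$ by an admissible $e^\omega g$ multiplies $\mathcal A_\Sigma$ and $\mathcal A^0_\Sigma[1]$ by
$$\exp\Big(c_LS-\tfrac12\sum_j\varepsilon_j\Delta_{\alpha_j}\omega(x_j)\Big).$$
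If there are no holes, it multiplies $(\mathrm{vol}/\det'\Delta)^{1/2}$ by $e^S$ (Polyakov's formula).

**(M) Moments.** For a free field, the chaos mass of a disc or boundary interval has all negative moments [RV, Thm. 2.12]. The total boundary mass has finite mean. The total area has finite moments of every order in $(0,2/\gamma^2)$ [H, Thm. 1], in particular of order $1/2$.

**(S) Structure constants.** Take the sphere ($d=2$) or the upper half-plane ($d=1$) with metric $g(z)|dz|^2$. Suppose the marked points, together with their mirror images if $d=1$, are three points $z_1,z_2,z_3$. Under the Seiberg bounds $\alpha_j<Q$ and $\frac12\sum\varepsilon_j\alpha_j>dQ$, conformal covariance gives $\langle\prod V_{\alpha_j}\rangle=\Gamma\cdot\mathbf C$, where
$$\Gamma=\frac1d\Big(\frac{\mathrm{vol}}{\det'\Delta}\Big)^{1/2}e^{-6Q^2S(g,\,|z|_+^{-4}|dz|^2)}\prod_jg(x_j)^{-\varepsilon_j\Delta_{\alpha_j}/2}\prod_{i<j}|z_i-z_j|^{d(\Delta_k-\Delta_i-\Delta_j)},$$
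with $\{i,j,k\}=\{1,2,3\}$ and $|z|_+=\max(|z|,1)$. The *structure constant* $\mathbf C$ depends only on the weights and cosmological constants. For positive cosmological constants it is given by the DOZZ, Hosomichi or Ponsot–Teschner formula, which are meromorphic in the weights [KRV, ARSZ]. For $\mu=0$ see [RZ].

**(P) Pearson's theorem** [RS, Thm. XI.7]. If $K,K_0$ are self-adjoint, $J$ is bounded and $KJ-JK_0$ is trace class, then $e^{itK}Je^{-itK_0}$ converges strongly as $t\to+\infty$ on the absolutely continuous subspace of $K_0$.

**(V) Verma modules** [KR, FB]. Let $\mathcal V_\Delta$ be the Verma module of central charge $c_L$, with highest weight vector $1$ and basis $L_{-\nu}1$ indexed by Young diagrams. For $\Delta>0$ its Shapovalov form $G_\Delta(\nu,\nu')$ is positive definite.

For $v=\sum v_nz^{n+1}\partial_z$ put $L(v)=\sum v_nL_n$. Conformal germs $f$ fixing $0$, with a choice of $\log f'(0)$, act by operators $U(f)$ with $U(z+tv)=1+tL(v)+O(t^2)$. On bounded levels, $U(f)$ is holomorphic in finitely many Taylor coefficients of $f$. With $\mathrm S$ the Schwarzian derivative,
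$$U(f)^{-1}L(v)U(f)=L(f^*v)-\tfrac{c_L}{12}\operatorname{Res}_0(f^*v\cdot\mathrm Sf).\tag{2.1}$$

### 2.3 Conformal blocks

Let $\Sigma$ be a connected piece without holes, with marked points of weights $\alpha_j<Q$. Cut it along $L$ circles and $L^+$ arcs into pieces $P$, called *pants*, such that each component of $\hat P^\#$ is a sphere with exactly three special points. The special points are the marked points and the centres of the caps.

A cut $e$ with parametrisation $\zeta$ gives local coordinates $\psi$ at two centres. On its incoming side $\psi|_{\mathbb T}=\zeta$, and on its outgoing side $\psi(z)=\zeta(1/z)$ on $\mathbb T$. For arcs these formulas are read on the double. If $\tau$ is the involution of the double, the mirror image of a circular hole has coordinate $\tau\psi(\bar z)$. Assign the weight $Q+ip_e$ to the incoming side and $Q-ip_e$ to the outgoing side.

Attach Verma modules to the three points of a sphere. At marked points only the vector $1$ is used. A trilinear form $B$ satisfies the *Ward identities* if
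$$\sum_kB(\dots,L(\psi_k^*v)\xi_k,\dots)=\frac{c_L}{12}\sum_k\operatorname{Res}_0(\psi_k^*v\cdot\mathrm S\psi_k)\,B(\xi_1,\xi_2,\xi_3)\tag{2.2}$$
for each rational vector field $v$ that is holomorphic away from one centre and vanishes at the other two points.

Choosing $\psi_k^*v=z^{1-n}(1+O(z))\partial_z$ removes a factor $L_{-n}$ from slot $k$ and lowers the total level. Hence $B=B(1,1,1)\,\omega$, where $\omega$ is the output of this recursion. This is the coefficient $\omega$ of [GRW2, Prop. 9.5].

The *conformal block of the double* is
$$\mathcal B(p)=\sum\ \prod_{\text{spheres}}\omega\ \prod_{\text{cuts of }\Sigma^\#}G^{-1}_{\Delta_{Q+ip_e}}(\nu,\nu').$$
The sum runs over a pair of diagrams of equal size for each of the $2L+L^+$ cuts of $\Sigma^\#$, and terms with the same sizes are grouped. Both lifts of a circle carry the same $p_e$. In [GRW2] this is $\tilde{\mathcal F}^{\mathcal G^\#}_{\mathbf p,\mathbf p,\mathbf p^+}$.

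Finally, let $\mathbf C_P$ be the structure constant of $\hat P$, and define the metric factor
$$C_P=\Gamma_{\hat P}\Big/\Big(2\pi\prod_{\rm holes}\kappa_\varepsilon\mathsf z_\varepsilon\Big).$$
It is entire and nowhere zero as a function of the weights.

### 2.4 The theorem

Put $I_e=\mathbb R_+$, unless the potential vanishes near $e$, in which case put $I_e=\mathbb R$. The second case requires $\mu=0$.

**Theorem.** *Let $\gamma\in(0,2)$. Suppose that on each $P$ the potential is not identically zero and*
$$s_P:=\tfrac12\sum_{x_j\in P}\varepsilon_j\alpha_j-\tfrac Q2\chi(P^\#)>0 .$$
*Then the series $\mathcal B(p)$ converges absolutely for almost every $p$, and*
$$\Big\langle\prod_jV_{\alpha_j}(x_j)\Big\rangle_\Sigma=\frac{2\pi\,\kappa_2^{L}\kappa_1^{L^+}}{(2\pi)^L(4\pi)^{L^+}}\int_{\prod_eI_e}\Big(\prod_PC_P\,\mathbf C_P\Big)\,\mathcal B(p)\,dp,$$
*with an absolutely convergent integral. The values of $\mathbf C_P$ are limits of its analytic continuation from $\operatorname{Re}\alpha<Q$. These limits exist for almost every $p$, and agree almost everywhere with the closed formulas in (S).*

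This contains [GRW2, Theorem 10.4]. Three remarks help with the comparison.

- The non-vanishing of the potential is the standing assumption (3.1) made there for amplitudes. Without it $\mathbf C_P$ is undefined.
- The range $\mathbb R$ for a cut without potential appears there in §11.
- The numerator is their $C_{\rm gluing}$, and $C_P$ is the factor they compute by capping in Lemma 10.1. For pants with $b$ holes and no Neumann boundary, their printed expansion has $2^{b-2}$ and $|\psi'(0)|^{-\Delta}$ where capping gives $2^{b/2-2}$ and $|\psi'(0)|^{2\Delta}$. These appear to be misprints.

From now on fix $0<\delta<\min(\gamma/32,\ \min_Ps_P/3)$.

## 3. Annuli

In §§3–6 we fix a type and, in type 1, the constants $\mu^{\rm b}$ on the two sides of an arc. An *annulus* is an unmarked annular piece with both ends parametrised anticlockwise.

### 3.1 Normalisation

Put $Z(\Sigma)=(\mathrm{vol}\,\hat\Sigma/\det'\Delta_{\hat\Sigma})^{c_L/2}$ and $\mathsf A_\Sigma=\mathcal A_\Sigma/Z(\Sigma)$. By (W), $\mathsf A_\Sigma$ is a conformal invariant of an unmarked piece.

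For an annulus $A$, let $T_A$ be the operator from the inner to the outer end with kernel $\kappa_\varepsilon Z(\mathrm{cap})\mathsf A_A$. Define $T^0_A$ in the same way without the potential. The adjoints belong to the annulus reflected by $z\mapsto1/\bar z$. By (G), gluing $A$ into a hole of $\Sigma$ gives
$$\mathsf A_\Sigma T_A=a\,\mathsf A_{\Sigma\cup A},\qquad a=\frac{Z(\Sigma\cup A)\,Z(\mathrm{cap})}{Z(\Sigma)\,Z(A)}.\tag{3.1}$$

The number $a$ is the same in the free theory. It does not change if we cap the other holes, change the metrics on the two sides conformally, or rotate the parametrisation of the seam. It equals $1$ if either side thereby becomes the cap.

Let $\mathcal S$ be the set of maps $f$ univalent near $\bar{\mathbb D}$ with $f(0)=0$ and $f(\bar{\mathbb D})\subset\mathbb D$. In type 1 we also require $f'(0)>0$. Write $T_f$ for the operator of $A_f=\bar{\mathbb D}\setminus f(\mathbb D)$. For these annuli $a=1$. So, for a hole with coordinate $\psi$,
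$$\mathsf A_{\dots,\psi,\dots}T_f=\mathsf A_{\dots,\psi\circ f,\dots},\qquad T_fT_h=T_{f\circ h}.\tag{3.2}$$
Gluing a marked cap into $A_f$ and using (W) gives
$$T_f\Psi_\alpha=|f'(0)|^{\varepsilon\Delta_\alpha}\Psi_\alpha,\qquad T^0_fe_\alpha=|f'(0)|^{\varepsilon\Delta_\alpha}e_\alpha.\tag{3.3}$$

**Lemma 1.** *Let $\alpha$ be real and $\phi=X+\varphi-\alpha\log|z|$ on the disc. With $M$ computed in the flat metric,*
$$T_f(e_\alpha F)(\varphi)=|f'(0)|^{\varepsilon\Delta_\alpha}e_\alpha\,\mathbb E\big[F\big((\phi\circ f+Q\log|f'|)|_{\mathbb T}\big)\,e^{-M(\phi;A_f)}\big].\tag{3.4}$$
*For $\alpha<Q$ we also have $\Psi_\alpha=e_\alpha\,\mathbb E\,e^{-M(\phi;\mathbb D)}$.*

*Proof.* Glue a free cap of weight $\alpha$ into $A_f$. This gives the disc with a metric $e^\sigma|dz|^2$, where $\sigma=0$ and $\sigma\circ f=-2\log|f'|$ on $\mathbb T$.

By (G), the left side of (3.4) is a fixed multiple of the free amplitude of this disc. The functional is $F$ of the field on the seam, times $e^{-M(A_f)}$. For the functional $1$ its value is given by (3.3).

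By Girsanov's theorem, the insertion and the curvature shift the field by $-\alpha\log|z|-\frac Q2\sigma$. The second term converts the potential to the flat one, and equals $Q\log|f'|$ on the seam. The same argument on the cap gives the formula for $\Psi_\alpha$. ∎

### 3.2 Monotonicity

Let $\tau_yu(c)=u(c+y)$.

**Lemma 2.** *We have $T_{e^{-t}z}=e^{-tH}$ and $T^0_{e^{-t}z}=e^{-tH_0}$, where $H\ge\varepsilon Q^2/4$ is self-adjoint and*
$$H_0=-\varepsilon^{-1}\partial_c^2+\varepsilon Q^2/4+N.$$
*The operator $R=H^{-1}$ satisfies $R\le H_0^{-1}$, and $\tau_yR\tau_{-y}$ is nonincreasing in $y$.*

*Proof.* Take $\alpha=Q$ in (3.4):
$$T_{e^{-t}z}F(\varphi)=e^{-\varepsilon Q^2t/4}\,\mathbb E\big[F(\varphi^t)e^{-M_t}\big],\qquad\varphi^t=(X+\varphi)(e^{-t}\,\cdot).$$
Here $M_t$ is the potential of this field on the flat cylinder or strip of length $t$. The zero mode of $\varphi^t$ is a Brownian motion of variance $2t/\varepsilon$. The other modes are independent Ornstein–Uhlenbeck processes preserving $\mathbb P$. This identifies $H_0$.

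The operators $T_{e^{-t}z}$ form a symmetric semigroup dominated by $e^{-tH_0}$. It is strongly continuous because $M_t\downarrow0$ as $t\downarrow0$.

Now approximate $M_t$ in three steps.

1. Remove a neighbourhood of the Neumann sides from the area term. The result is integrable for each initial $c$.
2. Take the conditional expectation given the paths of the modes $0,\dots,n$. This gives $\int_0^tw(\varphi^s)\,ds$ with $w=e^{\gamma c}w_1+e^{\gamma c/2}w_2$, where $w_1,w_2\ge0$ are built from Wick exponentials of the modes $1,\dots,n$.
3. Replace $w$ by $\min(w,k)$.

By monotone and martingale convergence, $M_t$ is an almost sure iterated limit of these integrals. By the ordinary Feynman–Kac formula and dominated convergence, $R$ is an iterated weak limit of operators $(H_0+w)^{-1}$, with $w\ge0$ bounded and nondecreasing in $c$. Both inequalities hold for these operators and pass to the limit. ∎

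### 3.3 Estimates

Let $J=1_{\{c<0\}}$.

**Lemma 3.**

(a) *If $P$ has $b$ holes, then $\mathcal A_P\in\mathcal H_\delta^{\otimes b}$.*

(b) *$T^0_A$ is a convolution in $c$ with an operator-valued kernel $k$ such that $\int e^{r|y|}\|k(y)\|^2_{HS}\,dy<\infty$ for all $r$. Hence $T_A^0$ and $T_A$ are bounded on $\mathcal H$ and $\mathcal H_{\pm\delta}$, and are Hilbert–Schmidt from $\mathcal H$ to $\mathcal H_{-\delta}$.*

(c) *$T_AJ-JT^0_A$ is Hilbert–Schmidt from $\mathcal H_{-\delta}$ to $\mathcal H_\delta$.*

(d) *If the potential on $A$ is nonzero, then $e^cT_A$ is Hilbert–Schmidt on $\mathcal H$.*

*Proof.* Glue the piece to its mirror image along all its holes. By (G), Girsanov, Gauss–Bonnet and Cauchy–Schwarz,
$$\|\mathcal A^0[F]\|_{L^2}^2\le C\int_{\mathbb R}e^{2sc}\,\mathbb E\big[F(c+Y)^2\big]\,dc.\tag{3.5}$$
Here $s=s_P$ for pants and $s=0$ for an annulus. The field $Y$ is the free field of the glued surface plus a deterministic function that is smooth away from the marked points. The zero modes on the holes are $c_k=c+Y_k$ with $Y_k$ Gaussian.

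We have $M(c+Y)\ge e^{\gamma c/2}M(Y)$ for $c\geq0$, and the reverse inequality for $c\leq0$. So (M) gives two bounds:

- if the potential is nonzero, $\mathbb E\,e^{-M(c+Y)}\le C_re^{-rc}$ for $c>0$ and every $r$;
- on an annulus, $\mathbb E[1-e^{-M(c+Y)}]\le\mathbb E\,M(c+Y)^{1/2}\le Ce^{\gamma c/4}$ for $c<0$.

Take $F=e^{\delta\sum|c_k|}e^{-M}$ for (a), and $F=e^{c_1}e^{-M}$ for (d). The integral (3.5) converges by Cauchy–Schwarz and the first bound.

For (b), the free kernel is invariant under a common shift of $c_1,c_2$, because $\int\mathrm{Scal}=0$. Take $F=1_{[0,1]}(c_1)e^{r|c_1-c_2|}$. The claims for $T_A$ follow because its kernel lies between $0$ and that of $T_A^0$.

For (c), take $F=e^{\delta(|c_1|+|c_2|)}F'$ with $F'=|e^{-M}1_{c_2<0}-1_{c_1<0}|\le1$. Gaussian tails and the second bound give $\mathbb EF'\le Ce^{-\gamma|c|/4}$. Hence $\mathbb EF^2\le Ce^{4\delta|c|-\gamma|c|/8}$, which is integrable. ∎

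## 4. The free field

Write $u\in\mathcal H$ as $u=\frac\varepsilon{4\pi}\int e_{Q+ip}\,u(p)\,dp$, so that $\|u\|^2=\frac\varepsilon{4\pi}\int\|u(p)\|_{\mathcal F}^2\,dp$. By Lemma 3(b), $T^0_A$ acts on $u(p)$ by a bounded operator $T^0_A(p)$. Also $H_0(p)=\varepsilon\Delta_{Q+ip}+N$.

**Lemma 4.** *Let $\alpha=Q+ip$. Then $\mathcal F^{\rm fin}$ is isometric to $\mathcal V_{\Delta_\alpha}$ in type 1 and to $\mathcal V_{\Delta_\alpha}\otimes\mathcal V_{\Delta_\alpha}$ in type 2, with the constant $1$ as highest weight vector. The operator $T_f^0(p)$ becomes $U(f)$ in type 1 and $U(f)\otimes U(\bar f)$ in type 2, where $\bar f(z)=\overline{f(\bar z)}$.*

We write $U(f)$ for the action in both types. In type 2 the second factor, with generators $\tilde L_n$, is attached to the mirror hole.

*Proof.* Identify Wick polynomials with ordinary polynomials, so that Wick exponentials become exponentials. The field $X+\varphi-c$ has covariance $-\log|z-w|$, plus $-\log|z-\bar w|$ in type 1. Let $\rho$ be a real trigonometric polynomial of mean zero, even in type 1. Formula (3.4) with $M=0$, continued analytically in $\alpha$, says that $T^0_f(p)$ maps $e^{\langle\rho,\varphi\rangle}$ to
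$$|f'(0)|^{\varepsilon\Delta_\alpha}\exp\Big(\big\langle\rho,\ \varphi\circ f+Q\log|f'|-\alpha\log|f/z|\big\rangle-\frac1\varepsilon\Big\langle\rho\otimes\rho,\ \log\Big|\frac{f(z)-f(w)}{z-w}\Big|\Big\rangle\Big).$$

Expanding in $\rho$ shows that $T^0_f(p)$ does not raise the level. It also shows that on bounded levels $T^0_f(p)$ depends smoothly on a finite jet of $f$. Every germ is brought into $\mathcal S$ by a dilation. So by (3.2) we obtain smooth representations of the connected groups of jets.

The derivative at $f=z+tz^{n+1}$ is $tL_n$ in type 1 and $tL_n+\bar t\tilde L_n$ in type 2, where
$$L_n=(n+1)Qj_n-\sum_{k\in\mathbb Z}:\!j_kj_{n-k}\!:,\qquad j_0=\frac\alpha2,\quad j_m=\frac12\partial_{\varphi_m},\quad j_{-m}=-m\varphi_m\quad(m\ge1).\tag{4.1}$$
The operator $\tilde L_n$ is the same with $\bar\varphi_m$ in place of $\varphi_m$.

Formula (4.1), for all $n\in\mathbb Z$, is the oscillator representation of central charge $c_L$. It satisfies $L_n^*=L_{-n}$ when $\alpha\in Q+i\mathbb R$ [KR, §3.4]. By (V) the descendants of $1$ are linearly independent, and by counting dimensions they span each level. ∎

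Write $\xi_\nu$ for the descendant basis, where $\nu$ is a diagram in type 1 and a pair of diagrams in type 2. Write $G$ for its Gram matrix. By (4.1), the coefficients of $\xi_\nu$ in the Wick monomials are real polynomials in $\alpha$.

## 5. The spectrum

In §5 and in Proposition 8 we assume that the potential on annuli is nonzero.

**Proposition 5.** *$H$ has purely absolutely continuous spectrum.*

*Proof.* We adapt Putnam's argument [RS, Thm. XIII.28]. Write $\partial=\partial_c$. Since $R\le H_0^{-1}$, the operator $\partial R^{1/2}$ is bounded. So $C=R\partial-\partial R$ is bounded, and $C\ge0$ by the monotonicity in Lemma 2.

Fix $r_0>0$. Let $\Pi$ be the spectral projection of $R$ for an interval $O\subset[r_0,\infty)$ with midpoint $r$. Then $\Pi C\Pi=[(R-r)\Pi,\Pi\partial\Pi]$, so
$$\|\Pi C^{1/2}\|^2=\|\Pi C\Pi\|\le|O|\,r_0^{-1/2}\|\partial R^{1/2}\|.$$

Now let $\Pi$ be the spectral projection of a Lebesgue null subset of $[r_0,\infty)$. Covering this set by intervals gives $C\Pi=0$. Thus the bounded operator $\partial\Pi$ commutes with $R$, and hence with $\Pi$. So $\partial$ maps $\operatorname{Ran}\Pi$ boundedly into itself, and $\operatorname{Ran}\Pi$ is invariant under every $\tau_y=e^{y\partial}$.

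On the other hand, $e^c\Pi=(e^ce^{-H})(e^H\Pi)$ is bounded by Lemma 3(d). For $u\in\operatorname{Ran}\Pi$, the quantity $e^y\|e^cu\|=\|e^c\tau_{-y}u\|$ is therefore bounded in $y$. Hence $u=0$. ∎

Let $\mathcal E\subset\mathcal H$ be the subspace where $u(p)=0$ for $p<0$, and let $\mathcal E_0$ be its level-zero part. Put
$$K=e^{-2H},\qquad K_0=e^{-2H_0},\qquad\Lambda=KJ-JK_0 .$$

**Proposition 6.** *The strong limit $W=\lim_{t\to+\infty}e^{itK}Je^{-itK_0}$ exists, maps $\mathcal E$ unitarily onto $\mathcal H$, and satisfies $HW=WH_0$.*

*Proof.* With $\Lambda_1=e^{-H}J-Je^{-H_0}$ we have
$$\Lambda=(e^{-H}e^{-\delta|c|})(e^{\delta|c|}\Lambda_1)+(\Lambda_1e^{\delta|c|})(e^{-\delta|c|}e^{-H_0}).$$
All four factors are Hilbert–Schmidt by Lemma 3, so $\Lambda$ is trace class. By (P) and Proposition 5, both $W$ and $W^*=\lim e^{itK_0}Je^{-itK}$ exist as strong limits. As always, $KW=WK_0$.

The operator $(1-J)K$ is compact by Lemma 3(d), $K$ has dense range, and $e^{-itK}\to0$ weakly. Hence $\|W^*u\|=\lim\|Je^{-itK}u\|=\|u\|$ for all $u$.

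On a fixed level, $K_0$ is multiplication by a function of $p$ whose derivative has the sign of $-p$. By non-stationary phase, $e^{-itK_0}$ sends wave packets with $p>0$ to $c=-\infty$, and those with $p<0$ to $c=+\infty$. So $W$ is isometric on $\mathcal E$ and zero on $\mathcal E^\perp$. It is onto because $W^*$ is isometric. ∎

Let $\Omega=\{Q-\eta+ip:\ 0<\eta<\delta,\ \eta|p|<1\}$.

**Proposition 7.** *The map $\alpha\mapsto\Psi_\alpha$ extends holomorphically from $(Q-\delta,Q)$ to $\Omega$, with values in $\mathcal H_{-\delta}$. If $h_\eta\to h$ in $C_c^\infty(0,\infty)$ as $\eta\downarrow0$, then*
$$\int h_\eta(p)\,\Psi_{Q-\eta+ip}\,dp\ \longrightarrow\ W\!\int h(p)\,e_{Q+ip}\,dp\quad\text{in }\mathcal H_{-\delta}.\tag{5.1}$$
*Moreover, $T_fW=WT^0_f$ on $\mathcal E_0$ for every $f\in\mathcal S$.*

*Proof.* Put $\lambda=e^{-2\varepsilon\Delta_\alpha}$. Then $K_0e_\alpha=\lambda e_\alpha$, so $(K-\lambda)Je_\alpha=\Lambda e_\alpha$, which lies in $\mathcal H$ by Lemma 3(c).

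Let $\alpha\in(Q-\delta,Q)$. Lemma 1 and monotone convergence give $\Psi_\alpha=\lim_n\lambda^{-n}K^ne_\alpha$. Here $\lambda>\|K\|$, so the part $(1-J)e_\alpha\in\mathcal H$ contributes nothing to the limit. For the other part,
$$\lambda^{-n}K^nJe_\alpha=Je_\alpha+\sum_{j<n}\lambda^{-j-1}K^j\Lambda e_\alpha .$$
Therefore
$$\Psi_\alpha=Je_\alpha-(K-\lambda)^{-1}\Lambda e_\alpha .$$
The right side is holomorphic on $\Omega$, because $\lambda\notin[0,\|K\|]$ there.

For $\alpha=Q-\eta+ip\in\Omega$ with $p>0$ we have $\operatorname{Im}\lambda<0$. Hence
$$\int h_\eta\Psi_\alpha\,dp=J\!\int h_\eta e_\alpha\,dp+i\int_0^\infty e^{itK}\Big(\int h_\eta\,e^{-it\lambda}\Lambda e_\alpha\,dp\Big)dt .$$
Since $\partial_p\lambda\neq0$, two integrations by parts in $p$ bound the inner integral by $C(1+t)^{-2}$, uniformly for small $\eta\geq0$. With $u=\int h\,e_{Q+ip}\,dp$, the limit as $\eta\downarrow0$ is therefore
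$$Ju+i\int_0^\infty e^{itK}\Lambda e^{-itK_0}u\,dt=Wu .$$

Finally, (3.3) extends to $\Omega$ by analytic continuation. Apply (5.1) to $h$ and to $h_\eta=|f'(0)|^{\varepsilon\Delta_\alpha}h$. This gives $T_fWu=WT^0_fu$ on a dense subset of $\mathcal E_0$. ∎

## 6. Liouville annuli are unitarily equivalent to free annuli

**Proposition 8.** *There is a unitary $\mathcal W:\mathcal E\to\mathcal H$ that equals $W$ on $\mathcal E_0$ and satisfies $T_A\mathcal W=\mathcal WT^0_A$ for every annulus $A$.*

*Proof.* **Step 1: matrix elements.** We claim that
$$\langle Wu',T_AWu\rangle=\langle u',T^0_Au\rangle\qquad(u,u'\in\mathcal E_0).\tag{6.1}$$
Cap both ends of $A$ and uniformise, with the centres at $0$ and $\infty$. Attaching long round annuli to $A$ shrinks the two holes until the unit circle separates them. Write $T_r$ for the operator of $z\mapsto rz$. For small $r$, (3.1) then gives
$$T_rT_AT_r=a\,T_h^*T_f,\qquad T^0_rT^0_AT^0_r=a\,(T^0_h)^*T^0_f,$$
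with the same $a>0$ and the same $f,h\in\mathcal S$. By Proposition 7, (6.1) holds for $u,u'\in T^0_r\mathcal E_0$, which is dense in $\mathcal E_0$.

By (3.1), $T_{A'}^*T_A$ is a multiple of the operator of an annulus, with the same multiple in the free theory. So (6.1) shows that
$$\mathcal W:\ T^0_Au\mapsto T_AWu\qquad(u\in\mathcal E_0)$$
extends to an isometry on the closed span of the vectors $T_A^0u$. It intertwines all annuli by (3.1). It equals $W$ on $T_r^0\mathcal E_0$, and hence on $\mathcal E_0$.

**Step 2: the span is $\mathcal E$.** Suppose $u\in\mathcal E$ is orthogonal to $(T^0_f)^*\mathcal E_0$ for all $f\in\mathcal S$. Let $u_N$ be its component of level $N$. Use the maps $f(rz)$, with $f\in\mathcal S$ a polynomial with rational coefficients and $r\in(0,1)$ rational. For almost every $p$ and all such $f,r$,
$$\sum_Nr^N\langle1,U(f)u_N(p)\rangle=0 .$$
Each coefficient vanishes. By continuity and scaling, it vanishes for all germs $f$. Differentiating products of one-parameter subgroups shows that $u_N(p)$ is orthogonal to every $\xi_\nu$. So $u=0$.

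**Step 3: $\mathcal W$ is onto.** The operator $W^*\mathcal W$ is an isometry of $\mathcal E$ commuting with $H_0$. In the spectral representation of $H_0$ it acts by an isometry on each fibre. The fibres are finite-dimensional, since only finitely many levels contribute at a given energy. So $W^*\mathcal W$ is unitary, and hence so is $\mathcal W$. ∎

If the potential on annuli vanishes, we take $\mathcal E=\mathcal H$ and $\mathcal W=1$, and we have $\Psi_\alpha=e_\alpha$. In both cases $\mathcal E$ corresponds to $p\in I$, with $I$ as in §2.4. Write $\check\varphi(z)=\varphi(1/z)$ on $\mathbb T$.

**Corollary 9.** *For almost every $p\in\mathbb R$ there is a linear map $\Phi_p:\mathcal F^{\rm fin}\to\mathcal H_{-\delta}$ with the following properties.*

(a) *For $t>0$, $\Phi_pe^{-tH_0(p)}$ extends boundedly to $\mathcal F$. The kernel of $e^{-2tH}$ satisfies*
$$e^{-2tH}(\varphi,\check\varphi')=\frac\varepsilon{4\pi}\int_I\sum_{\nu,\nu'}G^{-1}(\nu,\nu')\,(e^{-tH}\Phi_p\xi_\nu)(\varphi)\,(e^{-tH}\Phi_{-p}\xi_{\nu'})(\varphi')\,dp.\tag{6.2}$$
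*With terms of equal sizes grouped, the sum and integral converge absolutely in $\mathcal H_{-\delta}\otimes\mathcal H_{-\delta}$.*

(b) *For each annulus $A$, we have $T_A\Phi_p=\Phi_pT^0_A(p)$ for almost every $p$.*

(c) *$\Phi_p1=\lim_{\eta\downarrow0}\Psi_{Q-\eta+ip}$ in $\mathcal H_{-\delta}$.*

*Proof.* By Lemma 3(b), $\mathcal We^{-tH_0}=e^{-tH}\mathcal W$ is Hilbert–Schmidt from $\mathcal E$ to $\mathcal H_{-\delta}$. So it has a square-integrable kernel. This defines $\Phi_p$ for almost every $p\in I$, with
$$\mathcal Wu=\frac\varepsilon{4\pi}\int_I\Phi_pu(p)\,dp\quad(u\in e^{-tH_0}\mathcal E),\qquad\int_I\|\Phi_pe^{-tH_0(p)}\|_{HS}^2\,dp<\infty .$$
Every annulus has a round collar, so $T^0_A=e^{-tH_0}T^0_{A'}$ for some $t>0$. Thus the right side of (b) makes sense, and (b) for $p\in I$ follows from Proposition 8.

Part (c) is trivial without a potential. Otherwise, (5.1) says that the holomorphic function $w\mapsto\Psi_{Q+iw}$ has distributional boundary value $\Phi_p1\in L^2_{\rm loc}$ on $(0,\infty)$. Let $\Upsilon$ be the Cauchy integral of $\Phi_p1$ over a compact subinterval. Then $\Psi-\Upsilon$ above the interval and $-\Upsilon$ below it have the same distributional boundary values, so they continue each other analytically. Therefore
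$$\Psi_{Q-\eta+ip}=\Upsilon(p+i\eta)-\Upsilon(p-i\eta)+o(1).$$
The difference is the Poisson integral, which converges to $\Phi_p1$ at every Lebesgue point.

For negative $p$, use the antiunitary involution $\Theta u(\varphi)=\overline{u(\check\varphi)}$. It conjugates the coefficients of Wick monomials, so it maps $\xi_\nu$ at $p$ to $\xi_\nu$ at $-p$. It conjugates $T_A$ and $T_A^0$ to the operators of the complex conjugate annulus. Also $\Theta\Psi_\alpha=\Psi_{\bar\alpha}$, by continuation from real $\alpha$. Hence $\Phi_{-p}:=\Theta\Phi_p\Theta$ satisfies (b) and (c). Without a potential, this agrees with $\Phi_p\xi=e_{Q+ip}\xi$.

Finally, (6.2) is the kernel form of $e^{-2tH}=(e^{-tH}\mathcal W)(e^{-tH}\mathcal W)^*$. In an orthonormal basis of each level, absolute convergence is the Hilbert–Schmidt bound above. ∎

## 7. Ward identities

Only countably many annuli occur below. Fix a symmetric set $D\subset\mathbb R$ of full measure on which Corollary 9 holds for all of them and for all cuts. Amplitudes are paired bilinearly with vectors of $\mathcal H_{-\delta}$, as Lemma 3(a) allows.

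**Proposition 10.** *For $p_1,\dots,p_b\in D$,*
$$\mathcal A_P(\Phi_{p_1}\xi_1,\dots,\Phi_{p_b}\xi_b)=C_P\,\mathbf C_P\prod_{\text{spheres of }\hat P^\#}\omega(\xi),$$
*where the $k$-th hole has weight $Q+ip_k$ and the $\xi_k$ are descendant basis vectors.*

*Proof.* **Step 1: primary vectors.** For real $\alpha_k\in(Q-\delta,Q)$, the capped surface satisfies the Seiberg bounds, because $3\delta<s_P$. By (G) and (S),
$$\mathcal A_P(\Psi_{\alpha_1},\dots,\Psi_{\alpha_b})=C_P\,\mathbf C_P .$$
The left side continues $\mathbf C_P$ holomorphically to $\Omega^b$. By Corollary 9(c) it has a limit at every point of $D^b$. This proves the case $\xi_k=1$.

A meromorphic formula for $\mathbf C_P$ agrees with this limit wherever the formula is regular. When $P$ is glued to itself we need the hyperplane $p_1=-p_2$. The formula cannot have a pole along that hyperplane, since the limit is finite at almost all of its real points. So the formula is regular almost everywhere on it too.

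It remains to prove (2.2) on each sphere.

**Step 2: choice of coordinates.** By (G) and (W), up to a constant factor we may replace each marked point by a small hole filled with $\Psi_{\alpha_j}$. For coordinates $\psi=(\psi_k)$, let $B_\psi(\xi)$ be $\mathsf A_\psi$ paired with these $\Psi_{\alpha_j}$ and with the vectors $\Phi_{p_k}\xi_k$. By (3.2), (3.3), Lemma 4 and Corollary 9(b),
$$B_{\psi\circ f}=B_\psi\circ\textstyle\bigotimes_kU(f_k)\qquad(f_k\in\mathcal S).\tag{7.1}$$

By (2.1), the identities (2.2) hold for $\psi$ if and only if they hold for $\psi\circ f$. We may therefore take all $\psi_k$ to be Möbius maps, with the discs $\psi_k(2\bar{\mathbb D})$ disjoint on the double. The right side of (2.2) is then zero.

Let the pole be at hole 1, and normalise $\psi_1(z)=z$. There are three cases.

- (i) $P$ has no Neumann boundary.
- (ii) Hole 1 is an arc, so the Neumann boundary lies on the real line.
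- (iii) Hole 1 is a circle and $P$ has Neumann boundary. We choose $\psi_1$ so that the mirror image of $0$ is $z_2=\infty$. The Neumann boundary then lies on a circle $|z|=\ell$, which contains $z_3$.

**Step 3: sewing.** Fix $n\ge1$, and let $g_t(z)=z(1+ntz^{-n})^{1/n}$ be the flow of $z^{1-n}\partial_z$. Take $t$ small with rational coordinates, and real in case (ii). Let $A_t$ be the annulus with ends parametrised by $2z$ and $g_t(z)$.

The annulus $A_t$ is conformally equivalent to the reflection of $A_f$, where $f(z)=f_{\bar t}(z/2)$ and $f_s(z)=z(1-nsz^n)^{-1/n}$ is the flow of $z^{n+1}\partial_z$. By Lemma 4, on $\mathcal F^{\rm fin}$,
$$T^0_{A_t}(p)=2^{-H_0(p)}e^{tL_{-n}+\bar t\tilde L_{-n}},$$
where $\tilde L$ is omitted in type 1.

For a basis vector $\xi$, the series $2^{-H_0(p)/2}e^{tL_{-n}+\bar t\tilde L_{-n}}\xi$ has orthogonal terms. For small $t$ it has finite norm, by the same formula with $\sqrt2$ in place of $2$. So it is a norm-convergent power series near $t=0$. By Corollary 9(a,b), so is $T_{A_t}\Phi_p\xi$.

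Glue $A_t$ into the hole with coordinate $2z$. The constant $a(t)$ in (3.1) is even in $t$:

- In cases (i) and (ii), capping the other holes gives a cap, so $a(t)=1$.
- In case (iii), it gives a round annulus, and $A_{-t}$ is $A_t$ rotated by $\pi/n$.

**Step 4: straightening.** Put $F_t=m_t\circ F^0_t$, where
$$F^0_t=g_{-t}\quad\text{in (i) and (ii)},\qquad F^0_t(z)=g_{-t}(z)\,(1-n\bar t\ell^{-2n}z^n)^{-1/n}\quad\text{in (iii)}.$$
In cases (i) and (ii), $m_t$ is the Möbius map that fixes $0$ and makes $F_t$ fix $z_2$ and $z_3$. In case (iii), it is the rotation that makes $F_t$ fix $z_3$.

For small $t$, the map $F_t$ is conformal on the sewn surface and preserves the Neumann line or circle. The maps
$$h_1=F_t\circ g_t,\qquad h_k=\psi_k^{-1}\circ F_t\circ\psi_k\quad\text{(other holes of the piece)}$$
extend holomorphically over $\bar{\mathbb D}$, fix $0$, and are close to the identity. For $h_1$ this follows from $g_{-t}\circ g_t=\mathrm{id}$ and $g_t(z)^n=z^n+nt$.

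So the sewn surface is conformally the piece with coordinates $\psi_k\circ h_k$. Apply (3.1), and then (7.1) with the coordinates $\psi_k(2z)$ and the maps $h_k/2\in\mathcal S$. This gives
$$B_\psi\big(e^{tL_{-n}+\bar t\tilde L_{-n}}\xi_1,\ \xi_2,\dots\big)=a(t)\,B_\psi\big(U(h_1)\xi_1,\ U(h_2)\xi_2,\dots\big),\tag{7.2}$$
where the left side is the convergent series from Step 3.

**Step 5: differentiation.** We may assume $B_\psi\ne0$. Both $B_\psi$ terms in (7.2) are smooth in $t$, and they agree at $t=0$. So $a$ is the restriction of a smooth even function with $a(0)=1$, and its differential at $0$ vanishes.

Apply $\partial_t$ at $t=0$, using the Wirtinger derivative when $t$ is complex. Extend $F_t$ to the double by reflection and put $v=\partial_tF_t|_{t=0}$. Then $\partial_th_1=v+z^{1-n}$, and at every other special point of the double the derivative is $\psi_k^*v$. This includes the mirror image of hole 1, where the sewing map $g_{\bar t}$ has zero $\partial_t$-derivative. In case (i), $v=0$ on the mirror sphere.

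The terms $L_{-n}$ on the two sides of (7.2) cancel, leaving
$$\sum_kB_\psi(\dots,L(\psi_k^*v)\xi_k,\dots)=0 .$$
The field $v$ equals $-z^{1-n}\partial_z$ plus a Möbius field vanishing at $0$, and it vanishes at $z_2$ and $z_3$. As $n\geq1$ varies, these fields span all the fields in (2.2) with pole at hole 1. Applying $\partial_{\bar t}$ instead gives those with pole at the mirror hole. ∎

## 8. Proof of the theorem

The metric is a flat cylinder or strip near each cut. Remove from each $P$ a collar of small width $t$ at every hole, leaving $P'$.

By §3.1, $\kappa_\varepsilon$ times the amplitude of such a collar is $\beta e^{-tH}$ for a constant $\beta>0$. By (G), the corresponding operator for the full collar of width $2t$ is $\beta^2e^{-2tH}$. Also by (G),
$$\mathcal A_P=\mathcal A_{P'}\circ\bigotimes_{\rm holes}\beta e^{-tH},\qquad \Big\langle\prod_jV_{\alpha_j}\Big\rangle_\Sigma=2\pi\,\kappa_2^L\kappa_1^{L^+}\Big(\bigotimes_P\mathcal A_{P'},\ \bigotimes_e\beta_e^2\,e^{-2tH_e}(\varphi,\check\varphi')\Big).$$
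The variable $\check\varphi'$ accounts for the coordinate $\zeta(1/z)$ on the outgoing side.

By Lemma 3(a), the first tensor lies in a tensor product of spaces $\mathcal H_\delta$. So we may insert the absolutely convergent expansion (6.2) for every cut and apply Fubini's theorem. This includes cuts whose two sides belong to the same $P$.

The factors $\beta e^{-tH}$ turn each $\mathcal A_{P'}$ back into $\mathcal A_P$, and Proposition 10 evaluates every term. The measures $\frac\varepsilon{4\pi}dp$ produce the factor $(2\pi)^{-L}(4\pi)^{-L^+}$. This gives the stated formula, together with the bound
$$\int\Big|\prod_PC_P\mathbf C_P\Big|\sum_{\mathbf n}|\mathcal B_{\mathbf n}(p)|\,dp<\infty,\tag{8.1}$$
where $\mathcal B_{\mathbf n}$ is the group of terms of $\mathcal B$ with sizes $\mathbf n$.

It remains to show that $\sum_{\mathbf n}|\mathcal B_{\mathbf n}(p)|<\infty$ almost everywhere. This series is even in each $p_e$ and does not involve the cosmological constants, so we may take all of them positive. Then $\prod_PC_P\mathbf C_P$ is meromorphic in $p$. It is not identically zero, because the correlation function is positive. Hence it is nonzero almost everywhere, and (8.1) gives the claim. ∎

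## References

- [ARSZ] M. Ang, G. Remy, X. Sun, T. Zhu, *Derivation of all structure constants for boundary Liouville CFT*, arXiv:2305.18266.
- [BGKR] G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, *Semigroup of annuli in Liouville CFT*, arXiv:2403.10914.
- [BGKRV] G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, *The Virasoro structure and the scattering matrix for Liouville conformal field theory*, Probab. Math. Phys. 5 (2024).
- [C] J. Cardy, *Conformal invariance and surface critical behavior*, Nucl. Phys. B 240 (1984).
- [FB] E. Frenkel, D. Ben-Zvi, *Vertex Algebras and Algebraic Curves*, 2nd ed., AMS, 2004.
- [GKRV1] C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, *Conformal bootstrap in Liouville theory*, Acta Math. 233 (2024).
- [GKRV2] C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, *Segal's axioms and bootstrap for Liouville theory*, arXiv:2112.14859.
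- [GRW1] C. Guillarmou, R. Rhodes, B. Wu, *Conformal bootstrap for surfaces with boundary in Liouville CFT. Part 1: Segal axioms*, arXiv:2408.13133.
- [GRW2] C. Guillarmou, R. Rhodes, B. Wu, *Conformal bootstrap for surfaces with boundary in Liouville CFT. Part II: spectral resolution and bootstrap*, arXiv:2610.03539.
- [H] Y. Huang, *Moment bounds for Gaussian multiplicative chaos with higher-dimensional singularities*, arXiv:2302.06097.
- [KR] V. Kac, A. Raina, *Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras*, World Scientific, 1987.
- [KRV] A. Kupiainen, R. Rhodes, V. Vargas, *Integrability of Liouville theory: proof of the DOZZ formula*, Ann. of Math. 191 (2020).
- [RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics*, vols. III and IV, Academic Press.
- [RV] R. Rhodes, V. Vargas, *Gaussian multiplicative chaos and applications: a review*, Probab. Surv. 11 (2014).
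- [RZ] G. Remy, T. Zhu, *Integrability of boundary Liouville conformal field theory*, Comm. Math. Phys. 395 (2022).
- [T] J. Teschner, *Liouville theory revisited*, Class. Quantum Grav. 18 (2001).
- [Wu] B. Wu, *Conformal bootstrap on the annulus in Liouville CFT*, arXiv:2203.11830.
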